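\documentclass[a4paper,11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}
\usepackage{cite}
\usepackage{framed}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title{Extended Formulations for Rigidity Matroids\\ in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For every fixed dimension $d$ and every fixed $\eps>0$, the independence
polytope of a generic $d$-dimensional rigidity matroid has a
$(1+\eps)$-approximate extended formulation of polynomial size.
The same holds for every matroid represented over the rationals by an integer
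matrix whose columns have bounded $\ell_1$-norm.
The error cannot be removed when $d\geq 4$: every extended formulation of the
convex hull of the minimally rigid graphs on $n$ vertices has size
$2^{\Omega(n/\log^2 n)}$.
This exponent is optimal up to a polylogarithmic factor.
\end{abstract}

\section{Introduction}

Let $d$ be a positive integer and $G=(V,E)$ a simple graph on $n$ vertices.
Choose points $p_v\in\R^d$, $v\in V$, with algebraically independent coordinates.
To an edge $uv$ assign the vector of $(\R^d)^V$ that equals $p_u-p_v$ at $u$,
$p_v-p_u$ at $v$, and zero elsewhere.
These vectors represent the \emph{generic $d$-dimensional rigidity matroid} $\RR_d(G)$.
The bases of $\RR_d(K_n)$ are the \emph{minimally rigid graphs}.
They are the spanning trees when $d=1$ and the $(2,3)$-tight graphs when $d=2$ \cite{laman}.
For $d=3$, a rank formula \cite{cjt,graver} and a deterministic polynomial-time
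algorithm \cite{alg3} have been obtained very recently.
For $d\geq4$, no comparable description is known.

For a matroid $M$ on $E$ with rank function $r$, the \emph{independence polytope} $P(M)$ is
the convex hull of the incidence vectors of the independent sets.
Writing $x(A)=\sum_{e\in A}x_e$, Edmonds' theorem \cite[Chapter 40]{schrijver} states that
\[
P(M)=\{x\in\R^E \mid x\geq0,\ x(A)\leq r(A)\text{ for all }A\subseteq E\}.
\]
The \emph{base polytope} is its face $x(E)=r(E)$.
An \emph{extended formulation} of a polytope $Q$ is a system of linear equations and
inequalities whose solution set projects onto $Q$, and its \emph{size} is the
number of inequalities.
The smallest sizes for the two polytopes of a matroid differ by at most $2|E|$.
If $P(M)\subseteq Q\subseteq(1+\eps)P(M)$, we call an extended formulation of $Q$ a
\emph{$(1+\eps)$-approximate} extended formulation of $P(M)$.
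It is a single linear program that gives the maximum weight of an independent set,
within a factor $1+\eps$, for all weight functions.

The aim of this paper is to find out how well small linear programs can describe
rigidity beyond the plane.

Martin \cite{martin} found a formulation of size $O(n^3)$ for $d=1$, and
Pelleriti and Pokutta \cite{pp} showed that it is nearly optimal.
Iwata, Kamiyama, Katoh, Kijima and Okamoto \cite{ikkko} gave polynomial-size
formulations for all sparsity matroids, and hence for $d=2$; see also \cite{ckww}.
They raised the question of which classes of matroids have compact formulations.
Regular matroids do \cite{af,aprile}.
General matroids do not, by a counting argument of Rothvo\ss\ \cite{rothvoss13}.
Explicit hard matroids were recently given in \cite{bounded}, which leaves the
representable case open.
We know of no earlier polynomial-size formulation with arbitrarily small error for
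rigidity in any dimension $d\geq3$, and of no earlier superpolynomial lower bound for rigidity in any dimension.

We prove that for fixed $d$ and $\eps>0$ the polytope $P(\RR_d(G))$ has a
$(1+\eps)$-approximate extended formulation of polynomial size.
No combinatorial description of the matroid is needed.
The result holds for all integer matrices, and all matrices of integer
polynomials, in which each column has bounded complexity
(Theorems \ref{thm:integer} and \ref{thm:generic}).
Rows may be arbitrarily dense.
We also prove that for $d\geq4$ an exact formulation of $P(\RR_d(K_n))$ needs size
$2^{\Omega(n/\log^2n)}$, and that the size of an approximate one cannot be polynomial in
both $n$ and $1/\eps$ (Theorem \ref{thm:lower}).
Listing all independent sets gives size $2^{O(n\log n)}$.
So from dimension four on, rigidity polytopes behave like the matching polytope
\cite{rothvoss17,bp}, and unlike their counterparts on the line and in the plane.
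We do not settle whether an \emph{exact} polynomial-size formulation exists for $d=3$.
Our upper bounds are existence statements, and their exponents grow very fast with $1/\eps$.

The upper bound is a relaxation of Sherali--Adams type \cite{sa,clrs}.
It uses the idea behind L\"uck's approximation theorem \cite{lueck}: integrality of
determinants allows one to replace a rank by the trace of a polynomial.
Elek \cite{elek} used this idea to estimate Betti numbers of complexes of bounded degree.
Bl\"aser, Jindal and Pandey \cite{bjp} approximate the rank of a symbolic matrix by other means.
These results estimate one rank.
We have to certify all rank inequalities at once, with no bound on degrees.
The lower bound follows the outline of Rothvo\ss's proof for matchings \cite{rothvoss17},
in the information-theoretic form of \cite{bp,gjw}.
We apply it to a rational matroid, and then find that matroid as a minor of $\RR_4(K_n)$
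by means of the stresses of complete bipartite frameworks, which were described by Bolker and Roth \cite{br}.

\section{Slack matrices and decision trees}

We recall one standard tool for each direction.
The \emph{non-negative rank} of a matrix is the least number of non-negative
rank-one matrices that sum to it.

\begin{proposition}[Yannakakis \cite{yannakakis}; see also \cite{bfps}]
\label{prop:slack}
Suppose that $Q$ has an extended formulation of size $s$.
For any points $z_j\in Q$ and any inequalities $a_ix\leq b_i$ valid for $Q$,
the matrix $(b_i-a_iz_j)_{i,j}$ has non-negative rank at most $s+1$.
\end{proposition}

For upper bounds, consider a finite set of \emph{states}.
Each state determines a set $A\subseteq E$ and a number $\rho$, which we regard as functions of the state.
Certain functions of the state are designated as \emph{queries}.
A real function of the state is \emph{$c$-local} if a decision tree computes it with at most $c$ adaptive queries.
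A \emph{test} is the indicator function of the event that at most $c$ given queries have given answers.
By summing over the leaves of its tree, a non-negative $c$-local function is a non-negative
combination of tests.

Let $Q$ be the set of all $x\in\R^E$, $x\geq0$, such that the function $\rho-x(A)$ is a
non-negative combination of tests.
Call a linear functional $L$ on the real functions of the state \emph{admissible} if
it is non-negative on every non-negative $c$-local function.
We write $[\,\cdot\,]$ for the indicator of a statement.

\begin{proposition}
\label{prop:tests}
The set $Q$ has an extended formulation whose size is $|E|$ plus the number of tests.
Every $x\in Q$ satisfies $x(A)\leq\rho$ in every state.
A vector $x\geq0$ belongs to $Q$ if
$\sum_e x_eL([e\in A])\leq L(\rho)$ for every admissible $L$.
\end{proposition}

\begin{proof}
Take the coefficients of the tests as additional variables.
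Apart from the non-negativity of the variables, all constraints are equations.
The second statement is clear, and the third is Farkas' lemma.
\end{proof}

\section{A formulation for sparse matrices: when $\eps>0$}

Let $M$ be represented over the rationals by vectors $a_e\in\Z^J$, $e\in E$, with $\|a_e\|_1\leq k$,
and put $m=|E|$.
We may assume that no $a_e$ is zero and that $|J|\leq km$.
For a set $W$ of vectors, $r(W)$ is its rank and $J(W)$ is the union of its supports.
We use the same notation for subsets of $E$.
Since the supports of a basis of $A\subseteq E$ cover $J(A)$, we have
\begin{equation}
|J(A)|\leq k\,r(A). \label{eq:support}
\end{equation}
A \emph{piece} of a vector is obtained by keeping a non-empty set of its non-zero entries and
replacing the other entries by zero.

Choose $\delta$ such that $1/\delta\geq2$ is an integer and
\begin{equation}
\frac{(1+2\delta)(1+k\delta)+5k\delta}{1-\delta}\leq1+\eps. \label{eq:delta}
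\end{equation}
Let $D=D(k,\delta)\geq1$ be the constant of Lemma \ref{lem:sparsify} below, and set
\[
\Delta=k\delta^{-1-1/\delta},\qquad \Lambda=k^3D\Delta,\qquad t=(1+\Lambda)^{1/\delta},\qquad
f(z)=\frac{\log(1+tz)}{\log t}.
\]
By the Weierstrass theorem, there is a polynomial $p$ with $p(0)=0$ and
$|p'-f'|\leq\delta/\Lambda$ on $[0,\Lambda]$.
Let $g$ be its degree, and put $c=(kD+1)^g+\Delta(k\Delta+1)^g$.
All these choices depend only on $k$ and $\eps$.
We apply Proposition \ref{prop:tests} to the following data.

\begin{framed}
\noindent
{\bf Construction A}
\begin{description}
\item[States:] Pairs $(A,W)$, where $A\subseteq E$ and $W$ is a set of pieces of the vectors $a_e$, such that
\begin{enumerate}[(i)]
\item for $e\in A$, the vector $a_e$ is a sum of members of $W$ with disjoint supports;
\item each coordinate is in the support of at most $D$ members of $W$.
\end{enumerate}
\item[Queries:] For $e\in E$, whether $e\in A$. For $i\in J$, the list of members of $W$ whose support contains $i$.
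\item[Right-hand side:] With $H_W=k\Delta\sum_{u\in W}uu^\top$,
\[
\rho=\frac{\tr p(H_W)+5\delta|J(W)|}{1-\delta}.
\]
\end{description}
\end{framed}

There are at most $(k+1)m$ queries, each with at most $(2^km+1)^D$ answers.
Hence the size of the formulation is polynomial in $m$.
The absolute row sums of $H_W$ are at most $\Lambda$, so its spectrum lies in $[0,\Lambda]$.

Two things remain to be shown: (1) every $A$ occurs in a state with
$\rho\leq(1+\eps)r(A)$, so that $Q\subseteq(1+\eps)P(M)$, and (2) $P(M)\subseteq Q$.

\subsection{Existence of good states}

\begin{lemma}
\label{lem:sparsify}
There is $D=D(k,\delta)$ such that every $A\subseteq E$ occurs in a state $(A,W)$ with
$J(W)=J(A)$ and $r(W)\leq r(A)+\delta|J(A)|$.
\end{lemma}

\begin{proof}
Put $\theta=\delta/(2k)$ and choose $q\geq2$ with $(1-\theta^k)^q\leq\theta$.
Start with the set $W=\{a_e\mid e\in A\}$, and perform the following round for $s=k,k-1,\dots,2$.
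Call a vector $u$ a \emph{core} if it is a piece of $q$ distinct members $a$ of $W$, each with
support of size $s$, whose remainders $a-u$ have pairwise disjoint supports.
For each $a\in W$ with support of size $s$ that has a core as a piece, choose one such core $u$.
Simultaneously replace each such $a$ by $u$ and $a-u$.
Both are non-zero and have supports smaller than $s$.
Property (i) and the equation $J(W)=J(A)$ are preserved.

To bound the growth of the rank in a round, put each coordinate of $J(A)$ into a random set $Z$
independently with probability $\theta$.
A core lies in the span of the old set $W$ and the unit vectors of $Z$ as soon as one of
its $q$ remainders is supported in $Z$.
This fails with probability at most $\theta$.
Fix a maximal linearly independent set of cores; it has at most $|J(A)|$ members.
The rank grows by at most $|Z|$ plus the number of failures in this set.
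Taking expectations bounds the growth by $2\theta|J(A)|$.
Over all rounds it is at most $\delta|J(A)|$.

It remains to check (ii).
At most $(2k)^k$ vectors have any given support, which takes care of supports of size one.
The final vectors with support of size $s\geq2$ are those that survived round $s$.
Suppose that the number of them containing a coordinate $i$ is sufficiently large in terms of $k$ and $q$.
By the sunflower lemma \cite{er}, there are $q(2k)^k$ of them with distinct supports, any two of which
meet in the same set $K\ni i$.
Among these, $q$ agree on $K$.
Their common restriction to $K$ was a core, so they did not survive, a contradiction.
\end{proof}

On $[0,\Lambda]$ we have $f\leq1+\delta$, and thus $p\leq1+2\delta$.
As $p(0)=0$, it follows that $\tr p(H_W)\leq(1+2\delta)r(W)$.
By (\ref{eq:support}) and (\ref{eq:delta}), the state of Lemma \ref{lem:sparsify} has
$\rho\leq(1+\eps)r(A)$.
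This proves (1).

\subsection{Correctness}

Fix an independent set $I$ and an admissible functional $L$. Put
\[
w_e=L([e\in A]),\qquad y_i=L([i\in J(W)]).
\]
Admissibility gives $y\geq0$, and $0\leq w_e\leq y_i$ whenever $i\in\supp a_e$.
By Proposition \ref{prop:tests}, it is enough to prove $w(I)\leq L(\rho)$.

A coordinate may occur in many vectors of $I$, and a decision tree cannot inspect all of them.
We remove this obstacle by sorting the coordinates according to the order of magnitude of $y_i$.

\begin{lemma}
\label{lem:layers}
There are a partition $J_0,J_1,\dots,J_s$ of $J$ and disjoint sets $I_1,\dots,I_s\subseteq I$,
with union $I'$, such that $w(I')\geq w(I)-3\delta\,y(J)$ and the following hold for every $j\geq1$.
\begin{enumerate}[(a)]
\item If $e\in I_j$, then $\supp a_e\subseteq J_0\cup\dots\cup J_j$.
\item The restrictions $\hat a_e$ of $a_e$ to $J_j$, $e\in I_j$, are linearly independent.
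\item Each coordinate of $J_j$ is in the support of at most $\Delta$ of these restrictions.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the Laplace expansion of a non-zero maximal minor in the following form.
Given linearly independent vectors and a partition of the coordinates, the vectors can be
assigned to the parts so that those assigned to a part remain independent when restricted to it.
Moreover, there is an injection $\pi$ that sends each vector to a coordinate in its part and in its support.

If $y_i>0$, the \emph{level} of $i$ is the integer $\ell$ with $\delta^{\ell+1}<y_i\leq\delta^\ell$.
Some residue class of levels modulo $1/\delta$ carries $y$-weight at most $\delta\,y(J)$.
Let $J_0$ consist of its coordinates and those with $y_i=0$.
The other levels form runs of consecutive integers.
Let $J_1,\dots,J_s$ be the sets of coordinates of these runs, in order of increasing level.
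Within a run, the values $y_i$ differ by a factor of at most $\delta^{-1/\delta}$.
If $i'$ is in a later run than $i$, then $y_{i'}\leq\delta y_i$.

The Laplace expansion gives a partition $I_0,\dots,I_s$ of $I$ satisfying (b), and an injection $\pi$.
Discard $I_0$; since $w_e\leq y_{\pi(e)}$, this loses at most $y(J_0)\leq\delta\,y(J)$.
Next discard the elements that violate (a).
Each has $w_e\leq\delta y_{\pi(e)}$, so again we lose at most $\delta\,y(J)$.

Let $Z_j\subseteq J_j$ be the set of coordinates that now violate (c).
By (b) we have $|I_j|\leq|J_j|$, so $|Z_j|\leq k|J_j|/\Delta$ and
$y(Z_j)\leq(k/\Delta)\delta^{-1/\delta}y(J_j)=\delta\,y(J_j)$.
Apply the Laplace expansion to the restricted vectors of $I_j$ and the parts $Z_j$ and $J_j\setminus Z_j$.
Discard the elements assigned to $Z_j$, and move $Z_j$ to $J_0$.
This loses at most $\delta\,y(J)$ over all $j$, keeps (a) and (b), and establishes (c).
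\end{proof}

For a positive semidefinite matrix $H$ with index set $S$, write $H[T]$ for the principal
submatrix on $T\subseteq S$.
For $i\in S$ and $\phi\in\{f,p\}$, put
\[
\partial_i^\phi H=\tr\phi(H)-\tr\phi(H[S\setminus\{i\}]).
\]
Both quantities vanish if row $i$ of $H$ is zero.

\begin{lemma}
\label{lem:increment}
\begin{enumerate}[(a)]
\item $\partial_i^fH$ is non-negative and monotone in the positive semidefinite order.
It does not decrease when $H$ is replaced by a principal submatrix containing $i$.
\item If the spectrum of $H$ lies in $[0,\Lambda]$, then $|\partial_i^pH-\partial_i^fH|\leq\delta$.
\item $\partial_i^pH$ is determined by the rows within distance $g$ of $i$ in the graph of non-zero entries of $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\tr f(H)=\log\det(\mathrm{Id}+tH)/\log t$, so the Schur complement formula gives
\[
t^{\partial_i^fH}=\min\{z^\top(\mathrm{Id}+tH)z \mid z\in\R^S,\ z_i=1\}.
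\]
This implies (a).
The eigenvalues $\lambda_j$ of $H$ and $\mu_j$ of $H[S\setminus\{i\}]$ interlace:
$\lambda_1\geq\mu_1\geq\dots\geq\lambda_{|S|}\geq\mu_{|S|}:=0$.
As $\phi(0)=0$, the number $\partial_i^\phi H$ is the integral of $\phi'$ over the non-overlapping
intervals $[\mu_j,\lambda_j]$. This implies (b).
Finally, expanding traces of powers writes $\partial_i^pH$ as a sum over the closed walks of length at
most $g$ that visit $i$.
\end{proof}

Regard the vectors $\hat a_e$ as members of $\Z^J$, and put
$\hat H_A=\sum_{e\in I'\cap A}\hat a_e\hat a_e^\top$.
This matrix is block diagonal with respect to $J_0,\dots,J_s$, it vanishes on $J_0$,
and its absolute row sums are at most $k^2\Delta\leq\Lambda$.
Order $J$ so that $J_0$ comes first, then $J_1$, and so on.
Let $S_i$ consist of $i$ and all later coordinates.
We claim that in every state
\begin{equation}
\partial_i^fH_W[S_i]\geq\partial_i^f\hat H_A[S_i]. \label{eq:compare}
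\end{equation}
For $i\in J_0$ the right-hand side is zero.
Let $i\in J_j$ with $j\geq1$, and let $z$ be supported in $S_i$.
For $e\in I_j\cap A$, Lemma \ref{lem:layers}(a) gives $\hat a_e^\top z=a_e^\top z$.
By (i), this is a sum of at most $k$ terms $u^\top z$, where $u\in W$ is a piece of $a_e$.
Such a term vanishes unless $\supp u$ meets $J_j$, and in that case $u$ occurs for at most
$\Delta$ elements of $I_j$.
The Cauchy--Schwarz inequality gives
\[
\sum_{e\in I_j\cap A}(\hat a_e^\top z)^2\leq k\Delta\sum_{u\in W}(u^\top z)^2=z^\top H_Wz.
\]
The blocks of $\hat H_A$ other than the $j$-th do not affect $\partial_i^f\hat H_A[S_i]$.
So (\ref{eq:compare}) follows from Lemma \ref{lem:increment}(a).

Consequently the function
\[
\partial_i^pH_W[S_i]-\partial_i^p\hat H_A[S_i]+2\delta\,[i\in J(W)]
\]
is non-negative: use Lemma \ref{lem:increment}(b) if $i\in J(W)$, and note that otherwise
row $i$ of both matrices is zero.
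It is also $c$-local, by Lemma \ref{lem:increment}(c).
Indeed, a row of $H_W$ has at most $kD$ non-zero entries and is found by one query, while
a row of $\hat H_A$ has at most $k\Delta$ non-zero entries and is found by at most $\Delta$ queries.
Here it matters that the sets $I_j$ and $J_j$ depend only on $I$ and $L$, and not on the state.
We apply $L$ and sum over $i$. The sums telescope, and we get
\begin{equation}
L(\tr p(H_W))+2\delta\,y(J)\geq L(\tr p(\hat H_A)). \label{eq:first}
\end{equation}

Let $\Gamma$ be the Gram matrix of the vectors $\hat a_e$, $e\in I'$.
It is an integer matrix, and it is positive definite by Lemma \ref{lem:layers}(b).
Order $I'$ by non-increasing $w_e$, let $T_e$ consist of $e$ and all earlier elements,
and put $\gamma_e=\partial_e^f\Gamma[T_e]$.
For every initial segment $T$ of this order, $\det\Gamma[T]$ is a positive integer. Hence
\[
\sum_{e\in T}\gamma_e=\frac{\log\det(\mathrm{Id}+t\Gamma[T])}{\log t}\geq|T|,
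\]
and summation by parts gives $\sum_{e\in I'}w_e\gamma_e\geq w(I')$.
The matrices $\hat H_A$ and $\Gamma[I'\cap A]$ have the same non-zero eigenvalues, so
\[
\tr p(\hat H_A)=\sum_{e\in I'}[e\in A]\;\partial_e^p\Gamma[T_e\cap A],
\]
where the terms with $e\notin A$ are zero.
By Lemma \ref{lem:increment}(a) and (b), the term of $e$ is at least $(\gamma_e-\delta)[e\in A]$.
The difference is $c$-local, since a row of $\Gamma$ has at most $k\Delta$ non-zero entries.
Therefore
\begin{equation}
L(\tr p(\hat H_A))\geq\sum_{e\in I'}w_e(\gamma_e-\delta)\geq(1-\delta)\,w(I'). \label{eq:second}
\end{equation}
Since $y(J)=L(|J(W)|)$, Lemma \ref{lem:layers} and the inequalities (\ref{eq:first}) and (\ref{eq:second}) give
\[
w(I)\leq w(I')+3\delta\,y(J)\leq\frac{L(\tr p(H_W))+5\delta\,y(J)}{1-\delta}=L(\rho).
\]
This proves (2), and with it our first theorem.

\begin{theorem}
\label{thm:integer}
For every $k$ and $\eps>0$ there is a constant $C$ with the following property.
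If $M$ is represented over the rationals by $m\geq2$ integer vectors of $\ell_1$-norm at most $k$,
then $P(M)$ has a $(1+\eps)$-approximate extended formulation of size at most $m^C$.
\qed
\end{theorem}

\subsection{Generic matrices}

Call a vector with entries in $\Z[\xi_1,\dots,\xi_N]$ \emph{$k$-bounded} if its entries have
degree at most $k$ and the absolute values of all their coefficients sum to at most $k$.
Let $M$ be represented over $\mathbb{Q}(\xi_1,\dots,\xi_N)$ by $m$ such vectors.
We substitute small random integers for the variables, and control the loss by the following lemma.

\begin{lemma}[Dvir, Kopparty, Saraf, Sudan \cite{dkss}]
\label{lem:dkss}
The expected order of vanishing of a non-zero polynomial of degree at most $h$ at a uniformly
random point of $\{1,\dots,s\}^N$ is at most $h/s$.
\end{lemma}

Choose $0<\eta<1/2$ with $(1+\eta)/(1-2\eta)\leq1+\eps$, and put $s=\lceil k/\eta\rceil$.
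A point $\xi\in\{1,\dots,s\}^N$ gives a matroid $M_\xi$ with rank function $r_\xi\leq r$,
represented by integer vectors of $\ell_1$-norm at most $ks^k$.
For $A\subseteq E$, fix a non-zero minor of order $r(A)$ in the vectors of $A$.
Its degree is at most $k\,r(A)$.
It vanishes at $\xi$ to order at least $r(A)-r_\xi(A)$, because that many of its rows vanish at $\xi$
after constant row operations.
By Lemma \ref{lem:dkss}, the expectation of $r_\xi(A)$ is at least $(1-\eta)r(A)$.

Draw $q=\lceil m/\eta^2\rceil$ independent points.
By Hoeffding's inequality, the average of their values $r_\xi(A)$ is below $(1-2\eta)r(A)$ with
probability at most $e^{-2m}$.
So we can fix $q$ points for which this happens for no $A$.
The Minkowski sum of polymatroids is the polymatroid of the sum of their rank functions
\cite[Theorem 44.6]{schrijver}. Thus
\[
(1-2\eta)P(M)\subseteq\frac1q\sum_\xi P(M_\xi)\subseteq P(M).
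\]
Replace each summand by the $(1+\eta)$-approximation of Theorem \ref{thm:integer}, and scale by
$1/(1-2\eta)$.
The size of the resulting formulation is the sum of the $q$ sizes.
Since the vectors that represent $\RR_d(G)$ are $4d$-bounded, we obtain the following.

\begin{theorem}
\label{thm:generic}
For fixed $k$ and $\eps>0$, the independence polytope of every matroid represented by $k$-bounded vectors has a
$(1+\eps)$-approximate extended formulation of size polynomial in the number of elements.
In particular, for fixed $d$ and $\eps>0$, the polytope $P(\RR_d(G))$ has such a formulation of size $n^{O(1)}$
for every graph $G$ on $n$ vertices.
\qed
\end{theorem}

The theorem also covers rational simplicial matroids, cofactor matroids and
hyperconnectivity matroids of fixed dimension, and real matrix completion matroids of fixed rank.

\section{A lower bound for a rational matroid}

For the lower bound we start from a graphic matroid, add one vector, and contract it.
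Let $N=2^h$.
The \emph{butterfly} has the vertices $(i,x)$ with $0\leq i\leq h$ and $x\in\{0,1\}^h$.
The vertices $(i-1,x)$ and $(i,x')$ are adjacent if the words $x$ and $x'$ agree outside position $i$.
The \emph{route} from $x$ to $y$ is the path with vertices $(i,y_1\cdots y_ix_{i+1}\cdots x_h)$.
Attach to each vertex $(0,x)$ two pendant \emph{terminals} $x^+$ and $x^-$, of \emph{charge} $+1$ and $-1$.
All other vertices have charge zero, and the charge of a set is the sum over its members.
Let $V$ be the vertex set of this graph.

Take variables $u_v$, $v\in V$, and $u_*$.
The elements of the matroid $M_h$ are the linear forms $u_v-u_w$ for the edges $vw$, and the
\emph{anchors} $u_v-\beta u_*$ for $v\in V$ and $\beta\in\{0,1\}$.
Independence is linear independence modulo the form
$\tau=\sum_x(u_{x^+}-u_{x^-})$.
As in the communication view of slack matrices \cite{ffgt}, we give an inequality to Alice and a base to Bob.

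\begin{framed}
\noindent
{\bf Construction B}
\begin{description}
\item[Alice's input $a$:] Disjoint non-empty vertex sets of charge zero, called \emph{free parts},
and a label $\alpha_v\in\{0,1\}$ on every other vertex. The vertices labeled $1$ have total charge $0$.
The set $A(a)$ consists of the forms that vanish whenever $u$ is constant on each free part and
$u_v=\alpha_vu_*$ on the labeled vertices.
\item[Bob's input $b$:] A forest with vertex set $V$, a root in each component, and labels
$\beta_v\in\{0,1\}$ that are constant on components. The vertices labeled $1$ have total charge $1$.
The set $B(b)$ consists of the forms of the forest edges and the anchors $u_v-\beta_vu_*$ of the roots.
\end{description}
\end{framed}

The common zeros of the $|V|$ forms of $B(b)$ form the line $u=\beta u_*$, on which $\tau=u_*$.
So $B(b)$ is a base of $M_h$.
If $a$ has $\kappa(a)$ free parts, then $A(a)$ and $\tau$ vanish on a space of dimension $\kappa(a)+1$.
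So $A(a)$ has rank at most $|V|-\kappa(a)-1$ in $M_h$.
The slack of the inequality $x(A(a))\leq|V|-\kappa(a)-1$ at $B(b)$ is
\[
S(a,b)=|B(b)\setminus A(a)|-\kappa(a)-1.
\]
Put $m=\lfloor N/(100(h+1))\rfloor$, and assume $m\geq1$.
We will show that $S$ has non-negative rank $2^{\Omega(m)}$, even after a small constant is added to all entries.

\subsection{Blocks}

A \emph{block} is given by four \emph{terminal words} $x_1,\dots,x_4$ and a further word $y$.
It has five \emph{objects}: the terminals $x_1^+,x_2^+,x_3^-,x_4^-$, and the \emph{connector},
which is the vertex set of the four routes from the $x_i$ to $y$.
A set of objects is \emph{allowed} if it is empty or contains the connector.
A labeling of objects by $0$ and $1$ is \emph{neutral} if the objects labeled $1$ have total charge zero.
A label of an object is inherited by all its vertices.

A \emph{local input of Bob} is a neutral labeling $\beta$ of all five objects together with an
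allowed set $C$ on which $\beta$ is constant.
If $C\neq\emptyset$, its vertices are joined by a rooted spanning tree, fixed in advance for every connected vertex set.
All other vertices of the block are isolated.
A \emph{local input of Alice} is an allowed set $C'$ of charge zero together with a neutral labeling of the other objects.
If $C'\neq\emptyset$, its vertices form one free part.
Two local inputs are \emph{aligned} if their labels agree outside $C'$ and $C'\in\{\emptyset,C\}$.
An aligned block contributes zero to $|B(b)\setminus A(a)|-\kappa(a)$: if $C'=\emptyset$, all of Bob's forms in it
lie in $A(a)$, and otherwise all but the anchor of $C$ do.

The aligned pairs are the edges of a finite bipartite graph that does not depend on $h$ or on the block.

\begin{lemma}
\label{lem:connected}
The graph of aligned pairs is connected.
\end{lemma}

\begin{proof}
Write $a_\beta$ for the input of Alice with $C'=\emptyset$ and labeling $\beta$.
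Bob's input $(\beta,C)$ is aligned with $a_\beta$, and each input of Alice is aligned with some input of Bob.
So it suffices to connect the inputs $a_\beta$.
Let $C$ be a non-empty allowed set of charge zero on which $\beta$ is constant, and obtain $\beta'$ by
switching the label of $C$.
There is a path from $a_\beta$ to $a_{\beta'}$ through $(\beta,C)$, the input of Alice with free part $C$
and labels $\beta$ elsewhere, and $(\beta',C)$.
Thus we can switch the connector alone.
We can also switch it together with two terminals of opposite charge that have the same label as the connector.
These moves take every neutral labeling to zero.
\end{proof}

\subsection{Reduction to seven terminals}

Suppose that $\gamma>0$ and
\[
S(a,b)+\gamma=\sum_{\ell=1}^Rf_\ell(a)g_\ell(b),\qquad f_\ell,g_\ell\geq0.
\]
A \emph{layout} is a list of three terminal words, which specify two positive terminals and one negative terminal
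called the \emph{seed}, followed by $m$ blocks.
We require that all terminal words be distinct and the connectors be disjoint.
Local inputs for all blocks extend to inputs $a$ and $b$ as follows.
Outside the blocks, Alice labels everything $0$, and Bob leaves all vertices isolated and labels exactly the seed $1$.
If all blocks are aligned, then $S(a,b)=2$.

Fix a layout, and choose independent uniformly random aligned pairs $Z_1,\dots,Z_m$ for its blocks.
Let $D_i$ consist of a fair coin that selects a player, and that player's half of $Z_i$;
this conditioning comes from \cite{bjks}.
Given the resulting inputs $a,b$, and independently of the coins, draw an index $K$ with
$\Pr[K=\ell]=f_\ell(a)g_\ell(b)/(2+\gamma)$.
The $Z_i$ remain independent given $D=(D_1,\dots,D_m)$, so their mutual informations with $K$ satisfy
\[
\sum_{i=1}^m\mathrm{I}(K;Z_i\mid D)\leq\mathrm{I}(K;Z_1,\dots,Z_m\mid D)\leq\log_2R.
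\]
By symmetry among the blocks, the average of $\mathrm{I}(K;Z_1\mid D)$ over all layouts is at most $(\log_2R)/m$.

A \emph{frame} is a list of seven terminal words, which specify positive terminals $p_1,\dots,p_4$ and
negative terminals $q_1,q_2,q_3$, followed by a word $y$ and blocks numbered $2,\dots,m$.
We require that all terminal words be distinct, and that the connectors be disjoint from each other and from
the seven routes to $y$.
Consider the six triples
\[
p_1p_2q_1,\quad p_3p_4q_1,\quad p_1p_3q_2,\quad p_2p_4q_2,\quad p_1p_4q_3,\quad p_2p_3q_3.
\]
Each triple $T$ gives an injection from frames to layouts: take $T$ as the seed, and
the other four terminals, with $y$, as block $1$.

There are at least half as many frames as layouts.
Indeed, fix blocks $2,\dots,m$ that satisfy the requirements, and choose the other eight words at random.
The fixed connectors contain at most $4m$ of the $N$ vertices on each level of the butterfly, and a random route
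meets each level in a uniformly random vertex.
So we fail to get a frame with probability at most $21/N+28(h+1)m/N\leq1/2$.

The law of $(D_2,\dots,D_m)$ is the same for all six triples.
By averaging, there are a frame and a value $\mathbf d$ of $(D_2,\dots,D_m)$ such that
\begin{equation}
\mathrm{I}\bigl(K;Z_1\mid D_1,\ (D_2,\dots,D_m)=\mathbf d\bigr)\leq\frac{12\log_2R}{m}
\label{eq:info}
\end{equation}
in each of the six layouts.
Fix this frame and this value.
In each of the blocks $2,\dots,m$ one player's input is now determined, so the two players' inputs on these blocks
are independent of each other.
From now on, $a$ and $b$ denote inputs on the vertices outside these blocks.
Let $\bar f_\ell(a)$ and $\bar g_\ell(b)$ be the conditional expectations of $f_\ell$ and $g_\ell$ over
blocks $2,\dots,m$.
These blocks are aligned and do not contribute to $S$, so
\begin{equation}
S(a,b)+\gamma=\sum_\ell\bar f_\ell(a)\bar g_\ell(b). \label{eq:reduced}
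\end{equation}
A \emph{$T$-input} is one that arises from a local input on block $1$ in the layout of $T$.
In that layout, the probability of $K=\ell$ given $\mathbf d$ and an aligned pair $(a,b)$ of $T$-inputs is
$\bar f_\ell(a)\bar g_\ell(b)/(2+\gamma)$.

\subsection{Counting the slack}

We show that $\gamma$ and $(\log_2R)/m$ cannot both be arbitrarily small.
Suppose that both tend to zero along a sequence of factorizations.
The symbol $o(1)$ refers to this sequence.

Let $a_0$ be Alice's input with no free part and all labels $0$.
Let $b_T$ and $b_*$ be Bob's inputs without edges in which the label $1$ is carried exactly by $T$,
and exactly by the seven terminals, respectively.
Both $a_0$ and $b_*$ are $T$-inputs for every $T$, and $(a_0,b_T)$ is aligned.
Define measures on the indices by
\[
\nu_T(\ell)=\bar f_\ell(a_0)\bar g_\ell(b_T),\qquad \nu(\ell)=\bar f_\ell(a_0)\bar g_\ell(b_*).
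\]
By (\ref{eq:reduced}), their total masses are $2+\gamma$ and $6+\gamma$.

Fix $T$.
Each possible value of $(Z_1,D_1)$ has probability at least an absolute constant.
So by (\ref{eq:info}) and Pinsker's inequality, two aligned pairs that share an input
give laws of $K$ at total variation distance $o(1)$.
By Lemma \ref{lem:connected}, the same holds for any two aligned pairs.
Markov's inequality now gives a set $\LL_T$ in the support of $\nu_T$, with $\nu_T(\LL_T)\geq2-o(1)$, such that
\[
\bar f_\ell(a)\bar g_\ell(b)=(1+o(1))\,\nu_T(\ell)
\]
uniformly for $\ell\in\LL_T$ and aligned pairs $(a,b)$ of $T$-inputs.
Hence, for $\ell\in\LL_T$, the values of $\bar f_\ell$ at two inputs of Alice with a common neighbor have ratio $1+o(1)$,
and likewise for $\bar g_\ell$.
A second use of Lemma \ref{lem:connected} shows that
\[
\bar f_\ell(a)=(1+o(1))\bar f_\ell(a_0),\qquad \bar g_\ell(b)=(1+o(1))\bar g_\ell(b_*)
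\]
for $\ell\in\LL_T$ and \emph{all} $T$-inputs $a$ and $b$.
In particular, $\nu(\LL_T)\geq2-o(1)$.
Moreover, for any $T$-input $a$ and any $T'$-input $b$, equation (\ref{eq:reduced}) gives
\[
\nu(\LL_T\cap\LL_{T'})\leq(1+o(1))\,(S(a,b)+\gamma).
\]

Let $T\neq T'$, and suppose first that their negative terminals differ.
Then $T'\setminus T$ consists of one positive and one negative terminal.
Let $a$ have no free part and label exactly these two terminals $1$, and let $b=b_{T'}$.
Only the anchor of the third terminal of $T'$ is outside $A(a)$, so $S(a,b)=0$.

Suppose next that $T$ and $T'$ have the same negative terminal $q$. There are three such pairs.
Let $a$ have no free part and label exactly the four terminals outside $T$ by $1$.
Let $b$ be the $T'$-input in which all five objects are labeled $1$, and $C$ consists of the connector and
the two positive terminals of $T$.
Alice labels all of $C$ by $0$, so the forms of its edges lie in $A(a)$.
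Only the anchors of $C$ and of $q$ are outside $A(a)$, so $S(a,b)=1$.

Summing over the six triples and their unordered pairs, we reach the contradiction
\[
6+\gamma\geq\sum_T\nu(\LL_T)-\sum_{\{T,T'\}}\nu(\LL_T\cap\LL_{T'})\geq12-3-o(1).
\]
We have established the following lemma.

\begin{lemma}
\label{lem:hard}
There is an absolute constant $\gamma>0$ such that, whenever $m\geq1$, the matrix with entries
$S(a,b)+\gamma$ has non-negative rank at least $2^{\gamma m}$.
\qed
\end{lemma}

\section{A lower bound for rigidity matroids: when $d\geq4$}

We show that $M_h$ is a minor of $\RR_4(K_n)$ with $n=O(h2^h)$.

A \emph{network} is a simple graph with degrees between one and three, whose nodes are \emph{copy nodes} and
\emph{sum nodes}.
Its edges are called \emph{wires}.
A \emph{solution} puts a real number on each wire so that the numbers at a sum node add up to zero, and
the numbers at a copy node are equal; their common value is the \emph{value} of that node.

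Represent each variable of $M_h$ by a path of copy nodes, one for each occurrence.
Sum nodes of degree two and three give negation and addition.
So we can compute each element of $M_h$ as the value of a new copy node, its \emph{output node}, and
feed $\tau$ into a sum node of degree one.
Subdividing wires by copy nodes keeps the graph simple.
The forms have $O(h2^h)$ non-zero coefficients in total, all equal to $\pm1$, so there are $O(h2^h)$ nodes.
The solutions correspond to the vectors $u$ with $\tau(u)=0$.
Hence the values of the output nodes, as linear functions of the solution, represent $M_h$.

To turn the network into a graph, we use one kind of gadget.
Let $X$ and $Y$ be disjoint sets of at most four vertices each.
Obtain $X^+$ by adding five new vertices to $X$, and $Y^+$ by adding $6-|Y|$ new vertices to $Y$.
The gadget $K(X,Y)$ is the complete bipartite graph between $X^+$ and $Y^+$.
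It has $|X|+11$ vertices.

\begin{framed}
\noindent
{\bf Construction C}
\begin{description}
\item[Step 1:] Start with an edge $ab$.
For each node $\nu$ and each wire $w$ at $\nu$, take vertices $x(\nu,w)$ and $y(\nu,w)$.
All are new and distinct, except that the vertices $y(\nu,w)$ of a copy node are one vertex $y(\nu)$.
Let $X_\nu$ and $Y_\nu$ be the sets of $x$- and $y$-vertices of $\nu$.
\item[Step 2:] Process the nodes in some order.
For a sum node $\nu$, add $K(X_\nu\cup\{a\},Y_\nu\cup\{b\})$.
For a copy node, add $K(X_\nu,Y_\nu\cup\{b\})$ and the edge $a\,y(\nu)$.
In both cases, add the edge $x(\nu,w)\,y(\nu',w)$ for each wire $w$ from $\nu$ to an earlier node $\nu'$.
The single edges added in this step are the \emph{bars} of $\nu$.
\item[Step 3:] For each wire $w$ from $\nu$ to an earlier node $\nu'$, write $x,y,x',y'$ for
$x(\nu,w),y(\nu,w),x(\nu',w),y(\nu',w)$.
Add $K(\{b,y'\},\{x,x'\})$ and $K(\{y,y'\},\{a,x\})$.
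Call the edges $ay$, $ay'$, $xy$, $xb$, $x'y'$, $x'b$ and $xy'$ \emph{live}.
\end{description}
\end{framed}

The resulting graph has $O(h2^h)$ vertices.
Place them generically in $\R^4$, and let $F$ be the set of edges that are not live.
We first determine the linear dependencies among the edges, and then show that contracting $F$ simulates the network.

\subsection{Stresses}

A \emph{stress} is a linear dependency $\omega$ among the vectors of the edges; that is,
$\sum_u\omega_{uv}(p_u-p_v)=0$ at each vertex $v$.
In a gadget, the six points of $Y^+$ have an affine dependency $\mu$, which is unique up to scaling and has no zero entry.
For $x\in X$, let $\lambda^x$ be the affine dependency of $x$ and the five points of $X^+\setminus X$, normalized
by $\lambda^x_x=1$ and extended by zero to $X^+$.
Then $\omega_{uv}=\lambda^x_u\mu_v$, for $u\in X^+$ and $v\in Y^+$, is a stress. We call it a \emph{basic stress}.
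The calculation in the next proof is that of Bolker and Roth \cite{br}.

\begin{lemma}
\label{lem:gadget}
Every stress of $K(X,Y)$ is a linear combination of basic stresses.
If $|X|=|Y|=2$, this remains true after the two pairs $X$ and $Y$ are added as edges.
\end{lemma}

\begin{proof}
Put $\hat p_v=(1,p_v)\in\R^5$.
Extend a stress $\omega$ to a symmetric matrix $\Omega$, with zeros on the non-edges and with the diagonal that makes
the row sums zero.
Then $\sum_u\Omega_{uv}\hat p_u=0$ for all $v$, and hence
\[
\sum_{u,v\in X^+}\Omega_{uv}\hat p_u\hat p_v^\top
=-\sum_{u\in X^+,\,v\in Y^+}\Omega_{uv}\hat p_u\hat p_v^\top
=\sum_{u,v\in Y^+}\Omega_{uv}\hat p_u\hat p_v^\top.
\]
The equality of the outer terms is a linear relation among the matrices $\hat p_v\hat p_v^\top$ and, for the added edges $uv$,
the matrices $\hat p_u\hat p_v^\top+\hat p_v\hat p_u^\top$.
In both cases these are at most $15$ symmetric matrices of order five.
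They are linearly independent.
Indeed, if edges were added, their four ends have independent vectors $\hat p_v$, so the six matrices formed from them are independent.
The matrices $\hat p\hat p^\top$ span the $15$-dimensional space of symmetric matrices, so each further generic point
raises the dimension.

Thus $\Omega$ vanishes on $X^+\times X^+$ and on $Y^+\times Y^+$.
Each row of its $X^+\times Y^+$ block is then an affine dependency of $Y^+$, and each column is one of $X^+$.
So the block is $\lambda\mu^\top$ for an affine dependency $\lambda$ of $X^+$, and $\lambda$ is a combination of the $\lambda^x$.
\end{proof}

\begin{lemma}
\label{lem:stresses}
The basic stresses of the gadgets span all stresses of the graph of Construction C.
\end{lemma}

\begin{proof}
We follow the construction, starting from the edge $ab$ and introducing each vertex with its first edge.

When a gadget is added, it meets the current graph in a vertex set $Z$.
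This set is $\{b\}$ or $\{a,b\}$ in Step 2, and it is $X\cup Y$ with $|X|=|Y|=2$ in Step 3.
The edges of the gadget inside $Z$ are already present.
Let $\omega$ be a stress of the enlarged graph.
The forces that $\omega$ exerts through the new edges vanish outside $Z$, and have zero resultant and zero moment.
The points of $Z$ are affinely independent, so these forces can be cancelled by the edges of the complete graph on $Z$.
Hence $\omega$ agrees on the new edges with a stress $\omega'$ of the gadget together with that complete graph.
By Lemma \ref{lem:gadget}, $\omega'$ is a combination of basic stresses.
So $\omega-\omega'$ is a stress of the previous graph.

Next consider the addition of the bars of a node $\nu$, right after its gadget.
Translate so that $p_b=0$.
For a skew-symmetric matrix $\Theta$ that annihilates the points of $Z$, give each vertex $v$ of this gadget the velocity
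$\Theta p_v$, and give all other vertices velocity zero.
This velocity field is orthogonal to the vectors of all edges present except the new bars.
For a new bar $uv$ with $u$ in the gadget, the inner product is $-p_v^\top\Theta p_u$.
Thus the coefficients of any stress on the new bars form a linear relation among the bivectors $p_u\wedge p_v$.
For a sum node the relation holds in $\bigwedge^2(\R^4/\R p_a)$, of dimension three, and there are at most three bars.
For a copy node it holds in $\bigwedge^2\R^4$, of dimension six, and there are at most four bars.
Since the network is simple, the ends of the bars are pairwise distinct, and none lies in $Z$.
So we have generic decomposable bivectors.
They are linearly independent, because decomposable bivectors span the space.
Hence the bars create no new stress.
\end{proof}

\subsection{Correctness}

Let $\Sigma$ be the space of real functions $\sigma$ on the edges that vanish on $F$ and are orthogonal to all stresses.
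The coordinate functions on $\Sigma$ represent the rigidity matroid of our graph with $F$ contracted.
By Lemma \ref{lem:stresses}, $\Sigma$ is defined by $\sigma|_F=0$ and the equations
\[
\sum_{y\in Y}\mu_y\,\sigma(xy)=0\qquad(x\in X)
\]
of the gadgets $K(X,Y)$.

For $y\in Y_\nu$ put $c_y=-\mu_y/\mu_b\neq0$, where $\mu$ belongs to the gadget of $\nu$, and define $z_y=c_y\sigma(ay)$.
Since $ab\in F$, the equation of $a$ in the gadget of a sum node $\nu$ reads
$\sum_{y\in Y_\nu}z_y=0$.
The other equations fall into groups of six, one group for each wire.
In the notation of Step 3, and with non-zero constants $\alpha$ and $\beta$ coming from the two gadgets of the wire, they are
\begin{align*}
\sigma(xb)&=c_y\,\sigma(xy), & \sigma(x'b)&=c_{y'}\,\sigma(x'y'),\\
\sigma(xb)&=\alpha\,\sigma(x'b), & \sigma(xy')&=\alpha\,\sigma(x'y'),\\
\sigma(xy)&=\beta\,\sigma(ay), & \sigma(xy')&=\beta\,\sigma(ay').
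\end{align*}
The five live edges at $x$ and $x'$ occur in no other equation.
Leave out the equation $\sigma(xb)=\alpha\,\sigma(x'b)$.
The remaining five determine $\sigma$ on these edges from $\sigma(ay)$ and $\sigma(ay')$, and give
$\sigma(xb)=\beta z_y$ and $\alpha\,\sigma(x'b)=\beta z_{y'}$.
So the omitted equation says exactly that $z_y=z_{y'}$.

Putting this common number on the wire is therefore a linear isomorphism from $\Sigma$ to the space of solutions of the network.
The value of a copy node $\nu$ is a fixed non-zero multiple of $\sigma(a\,y(\nu))$.
Consequently, after $F$ is contracted, the edges $a\,y(\nu)$ of the output nodes form a copy of $M_h$.
To pass to higher dimensions we use the coning theorem.

\begin{lemma}[Whiteley \cite{whiteley}]
A graph is independent in dimension $d$ if and only if the graph obtained by joining a new vertex to all its
vertices is independent in dimension $d+1$.
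Thus $\RR_d(K_n)$ is a minor of $\RR_{d+1}(K_{n+1})$.
\end{lemma}

Fix $d\geq4$, let $n$ be large, and let $\gamma$ be the constant of Lemma \ref{lem:hard}.
We can choose $h$ with $h2^h=\Theta(n)$ such that $M_h$ is obtained from $\RR_d(K_n)$ by contracting an independent set
$F_0$ and restricting to a set $E_0$.
Then $m=\Omega(n/\log^2n)$.
Take a $(1+\eps)$-approximate extended formulation of $P(\RR_d(K_n))$ of size $s$, where $0\leq\eps\leq\gamma/(dn)$.
Add the equations $x_e=1$ for $e\in F_0$ and $x_e=0$ for $e\notin E_0\cup F_0$, and project to $\R^{E_0}$.
The image contains $P(M_h)$.
Since $\RR_d(K_n)$ has rank at most $dn$, its points satisfy
\[
x(A)\leq(1+\eps)\bigl(r_{M_h}(A)+|F_0|\bigr)-|F_0|\leq r_{M_h}(A)+\gamma\qquad(A\subseteq E_0).
\]
Proposition \ref{prop:slack} and Lemma \ref{lem:hard} give $s+1\geq2^{\gamma m}$.
For larger $\eps$, apply this after restricting the formulation to a complete subgraph on $\lfloor\gamma/(d\eps)\rfloor$ vertices.
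This completes the proof of our last theorem.

\begin{theorem}
\label{thm:lower}
Fix $d\geq4$.
Every extended formulation of the base polytope or the independence polytope of $\RR_d(K_n)$ has size
$2^{\Omega(n/\log^2n)}$.
More generally, with $n'=\min\{n,1/\eps\}$ sufficiently large, every $(1+\eps)$-approximate extended formulation of
$P(\RR_d(K_n))$ has size $2^{\Omega(n'/\log^2n')}$.
\qed
\end{theorem}

\end{document}
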